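\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}

\title[$W^{2,p}$ estimates for the complex Monge-Amp\`ere equation]{$W^{2,p}$ estimates for the complex Monge-Amp\`ere equation with bounded right hand side}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove $W^{2,p}$ estimates for the complex Monge-Amp\`ere equation when the right hand side $f$ lies between two arbitrary positive constants. Some $p>1$ is always allowed, every $p<c_n/\eps$ is allowed when $\log f$ has oscillation $\eps$, and every finite $p$ is allowed when $f$ is continuous. The order $1/\eps$ is optimal. The estimates hold for solutions close to a function with bounded Laplacian, for H\"older continuous solutions with zero boundary values, and for all bounded solutions on a compact K\"ahler manifold.
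\end{abstract}

\maketitle

\section{Introduction}

The Monge-Amp\`ere equation prescribes the determinant of the Hessian of a convex function, or of the complex Hessian of a plurisubharmonic function. A bound on the determinant does not bound the individual eigenvalues, and a basic problem is to find out how much integrability of the second derivatives it does give. In the real case the answer is known.

\begin{thm}\label{real}
Let $\Omega\subset\mathbb R^n$ be convex with $B_1\subset\Omega\subset B_n$. Let $u$ be a convex solution of $\det u_{ij}=f$ with $u=0$ on $\partial\Omega$.
\begin{enumerate}
\item \textup{(Caffarelli \cite{Ca})} If $|f-1|\le\eps(n,p)$, or if $f$ is continuous and positive, then $u\in W^{2,p}(B_{1/2})$.
\item \textup{(De Philippis-Figalli-Savin \cite{DFS}, Schmidt \cite{Sch}, following \cite{DF})} If $0<\lambda\le f\le\Lambda$, then $u\in W^{2,p}(B_{1/2})$ for some $p=p(n,\lambda,\Lambda)>1$.
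\end{enumerate}
\end{thm}

The proofs depend on the geometry of the sections of a convex function, which is not available for plurisubharmonic functions. Cheng and Xu constructed sections in a perturbative situation and obtained a partial analogue of (1). Below, $MA(u)$ is the Bedford-Taylor operator, equal to $\det u_{i\bar j}$ for smooth $u$, and $n\ge2$.

\begin{thm}[\cite{CX}]\label{CX}
Suppose $C_0^{-1}I\le (w_0)_{i\bar j}\le C_0I$ and $|D^3w_0|\le C_0$ in $B_1\subset\mathbb C^n$. If $u\in PSH(B_1)\cap C(B_1)$ satisfies $|u-w_0|\le\delta_0(n,C_0)$ and $|MA(u)-1|\le\eps(n,p)$, then $u\in W^{2,p}(B_{1/2})$ and $\sum_i1/u_{i\bar i}\in L^p(B_{1/2})$.
\end{thm}

There has been much recent progress for more regular $f$. For H\"older continuous $f$, Li-Wang-Zheng \cite{LWZ} proved the $C^{2,\alpha}$ estimate on compact K\"ahler manifolds, and Huang-Zhang \cite{HZ} proved it on strongly pseudoconvex domains. Deng et al.\ \cite{D+} proved it locally for $C^{1,\gamma}$ solutions with $\gamma>1-2/n$. Hu-Sheng \cite{HS} obtained an interior $C^2$ estimate under a quadratic lower bound on $u$, when $f$ is Dini continuous and $\Delta f^{1/n}$ is bounded below. In the other direction, Wang-Wang \cite[Corollary 1.4]{WW} found a continuous solution of $MA(u)=1$ with zero boundary values on a bounded hyperconvex domain which is not in $W^{2,1}_{loc}$. So Theorem \ref{real} cannot be carried over word for word. To our knowledge, Theorem \ref{CX} and its corollaries have remained the only $W^{2,p}$ estimates for merely bounded $f$, and no analogue of Theorem \ref{real}(2) was known.

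In this paper we prove complex versions of both parts of Theorem \ref{real}. We assume that
\begin{equation}\label{dens}
e^F\le f\le e^{F+\eps}\qquad\text{for some smooth function $F$ and some $\eps>0$.}
\end{equation}
Here $\eps$ need not be small. If $\lambda\le f\le\Lambda$, we may take $F=\log\lambda$ and $\eps=\log(\Lambda/\lambda)$. If $f$ is continuous and positive, we may take $\eps$ as small as we like. In \eqref{pn} we define an exponent $p_n(\eps)$, depending only on $n$ and $\eps$, such that
\[
p_n(\eps)>1\quad\text{and}\quad p_n(\eps)>\frac1{10n\eps}\qquad\text{for all }\eps>0 .
\]

\begin{thm}\label{main}
Given $C_0$ and $0<\lambda\le\Lambda$, there is $\delta_0=\delta_0(n,C_0,\lambda,\Lambda)>0$ with the following property. Let $w_0\in C^2(B_1)$ satisfy $|w_0|\le C_0$ and $\Delta w_0\le C_0$. Let $u\in PSH(B_1)\cap C(B_1)$ satisfy $|u-w_0|\le\delta_0$ and $MA(u)=f$, where $\lambda\le f\le\Lambda$ and \eqref{dens} holds. Then
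\[
\|u\|_{W^{2,p}(B_{1/2})}\le C\qquad\text{for }1<p<p_n(\eps),
\]
where $C$ depends only on $n,p,C_0,\lambda,\Lambda,\eps$ and $\|F\|_{C^2(B_{0.9})}$.
\end{thm}

This contains Theorem \ref{CX}. Indeed, the function $w_0$ there is bounded after subtracting a pluriharmonic polynomial, and $\sum_i1/u_{i\bar i}\le n(\Delta u)^{n-1}/f$ a.e.\ when $u\in W^{2,n}$. The main gain is that $f$ need not be close to a constant. The closeness of $u$ to $w_0$ can also be replaced by a boundary condition.

\begin{thm}\label{domain}
Let $\Omega\subset\mathbb C^n$ be a bounded domain. Let $u\in PSH(\Omega)$ be locally H\"older continuous, and suppose $MA(u)=f$ satisfies \eqref{dens}. If $w\in PSH(\Omega)\cap C(\Omega)$ and $\liminf_{z\to\partial\Omega}(u-w)\ge0$, then
\[
u\in W^{2,p}_{loc}(\{u<w\})\qquad\text{for }1<p<p_n(\eps).
\]
In particular, if $u=0$ on $\partial\Omega$, then $u\in W^{2,p}_{loc}(\Omega)$. If moreover $u\in C^\alpha(\bar\Omega)$, its norm on $\Omega'\Subset\Omega$ is bounded in terms of $p,\eps,\alpha,\Omega,\Omega'$, $\|F\|_{C^2(\Omega)}$ and $\|u\|_{C^\alpha(\bar\Omega)}$.
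\end{thm}

The example of \cite{WW} shows that H\"older continuity cannot be weakened to continuity. The H\"older continuous singular solutions of \cite{He} show that the function $w$ cannot be dispensed with. On a compact manifold no additional hypothesis is needed.

\begin{thm}\label{compact}
Let $(X,\omega)$ be a compact K\"ahler manifold. Let $u$ be a bounded $\omega$-plurisubharmonic solution of $(\omega+\sqrt{-1}\partial\bar\partial u)^n=f\omega^n$ with $\sup u=0$, where $f$ satisfies \eqref{dens}. Then $\|u\|_{W^{2,p}(X)}\le C$ for $1<p<p_n(\eps)$, where $C$ depends only on $(X,\omega),p,\eps$ and $\|F\|_{C^2}$.
\end{thm}

We list two consequences.

\begin{cor}\label{cont}
In each of Theorems \ref{main}, \ref{domain} and \ref{compact}, if $f$ is continuous then $u\in W^{2,p}_{loc}$ for all $p<\infty$ on the set in question, and hence $u\in C^{1,\gamma}_{loc}$ for all $\gamma<1$. If $f\in C^\beta$ with $0<\beta<1$, then $u\in C^{2,\beta}_{loc}$ there.
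\end{cor}

On compact manifolds the last assertion is the theorem of \cite{LWZ}. For continuous $f$, the gradient estimate of Chen-Cheng \cite{CC} requires a Dini type condition.

\begin{cor}\label{spc}
Let $\Omega$ be smooth, bounded and strongly pseudoconvex. If $u\in PSH(\Omega)\cap C(\bar\Omega)$ vanishes on $\partial\Omega$ and $0<\lambda\le MA(u)\le\Lambda$ with $\lambda<\Lambda$, then $u\in W^{2,p}_{loc}(\Omega)$ for $1<p<p_n(\log(\Lambda/\lambda))$.
\end{cor}

Proposition \ref{example} shows that the order $1/\eps$ in Theorems \ref{main} and \ref{domain} is optimal. We do not determine the best constant in front of it.

Let us describe the proof. It uses neither sections nor covering lemmas. Suppose for simplicity that $X$ is a flat torus, and write $\omega_u=\omega+\sqrt{-1}\partial\bar\partial u$. Let $v$ be the least function above $u$ with $\tr\omega_v\le T$. The set $U=\{v>u\}$ contains $\{\tr\omega_u>T\}$ and takes the place of a Calder\'on-Zygmund covering of it. The key point is that $v$ is again a plurisubharmonic subsolution of the Monge-Amp\`ere equation. This forces $\omega_u$ to be comparable to $\omega_v$ on most of $U$, while integration by parts shows that $\tr\omega_u$ has average $T$ on $U$. Together these facts give a power decay for the distribution function of $\tr\omega_u$.

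To localize, we let $T$ grow very fast away from a point where $u$ is almost touched from below by a plurisubharmonic function. We show that such functions exist by solving a second obstacle problem, for the operator $\sigma_{n-1}$.

Several ingredients are borrowed. The obstacle problem for the Laplacian is the classical partial balayage \cite{GS}. Our exponential penalization is in the spirit of Berman \cite{Be}, and we control it with the inequality of Aubin and Yau \cite{Au,Yau}. Lemma \ref{contact} is a pluripotential version of the contact set estimates in \cite{Ca,CX}. The final iteration of Gehring type is as in \cite{DFS}.

Section 2 collects preliminaries. Section 3 reduces the theorems to a smooth problem on a compact manifold. Section 4 solves the obstacle problems and constructs the supporting functions. Section 5 contains two measure estimates for $U$, and Section 6 proves the theorems. Section 7 contains the corollaries and the example.

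\section{Preliminaries}

We write $dd^c=\sqrt{-1}\partial\bar\partial$ and $\omega_u=\omega+dd^cu$. In $\mathbb C^n$ we take $\omega=dd^c|z|^2$. The symbols $\tr$ and $\Delta=\tr dd^c$ refer to $\omega$, while $\tr_v$ and $\Delta_v$ refer to $\omega_v$. We denote by $\sigma_k(\omega_v)$ the $k$-th elementary symmetric function of the eigenvalues of $\omega_v$ with respect to $\omega$.

A function with bounded complex Hessian lies in $W^{2,q}$ for all $q<\infty$. It has a second order Taylor expansion a.e., and its Bedford-Taylor products can be computed pointwise.

We use freely the comparison principle, the Chern-Levine-Nirenberg inequality, and the continuity of Bedford-Taylor products under uniform convergence. We also need the following facts from \cite{BT,Di,GZ}. They extend to $\omega$-plurisubharmonic functions by adding local potentials.

\begin{lem}\label{pp}
Let $a,b$ be bounded plurisubharmonic functions.
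\begin{enumerate}
\item If $a\le b$, then $\mathbf 1_{\{a=b\}}MA(a)\le\mathbf 1_{\{a=b\}}MA(b)$.
\item If $MA(a)\ge g_1$ and $MA(b)\ge g_2$ for bounded functions $g_i\ge0$, then $MA(a+b)\ge(g_1^{1/n}+g_2^{1/n})^n$.
\item If $a$ is the largest plurisubharmonic function below a continuous function $\psi$, then $MA(a)$ is carried by $\{a=\psi\}$.
\end{enumerate}
\end{lem}

For smooth data and $f>0$, the equation has smooth solutions in a ball \cite{CKNS} and on a compact K\"ahler manifold \cite{Yau}. Normalized solutions converge uniformly if the densities are uniformly bounded and converge in $L^2$ and, in the ball, the boundary values converge uniformly \cite{K1}. On a compact K\"ahler manifold, a normalized bounded solution with bounded density is H\"older continuous, with exponent and norm controlled by $\|f\|_{L^\infty}$ and $(X,\omega)$ \cite{K2}.

We also use the Evans-Krylov theorem in the form of \cite{TWWY}: if $\omega_v>0$, and $\|v\|_{L^\infty}$, $\Delta v$ and a H\"older norm of $\log\sigma_k(\omega_v)$ are bounded, then $v$ is bounded in $C^{2,\gamma}$ for some $\gamma>0$.

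The next lemma is a version of the Aubin-Yau inequality.

\begin{lem}\label{AY}
Let $(X,\omega)$ be compact K\"ahler, let $v$ be smooth with $\omega_v>0$, and let $1\le k\le n$. Suppose $dd^c\log(\omega_v^n/\omega^n)\ge-C'\omega$ at a point $x$, where $C'\ge0$. Then
\[
\Delta_v\log\sigma_k(\omega_v)\ge-(C'+C_X)\tr_v\omega\quad\text{at }x.
\]
Here $C_X$ depends only on $(X,\omega)$, and $C_X=0$ if $\omega$ is flat.
\end{lem}

\begin{proof}
Take normal coordinates for $\omega$ at $x$ in which the matrix $g$ of $\omega_v$ is diagonal at $x$, with entries $\mu_i$. For $|I|=k$ let $g_I$ be the principal submatrix, and put $p_I=\det g_I(x)/\sigma_k(\omega_v)(x)$. By concavity of the logarithm, near $x$ we have
\[
\log\sigma_k(\omega_v)\ge\log\sum_I\det g_I-C|z|^2\ge\sum_Ip_I\log\frac{\det g_I}{p_I}-C|z|^2,
\]
with equality at $x$. At $x$,
\[
\Delta_v\log\det g_I=\sum_{i\in I}\frac{\Delta_vg_{i\bar i}}{\mu_i}-\sum_{i,j\in I}\sum_l\frac{|\partial_lg_{i\bar j}|^2}{\mu_i\mu_j\mu_l}.
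\]
The K\"ahler condition gives
\[
\Delta_vg_{i\bar i}=\partial_i\partial_{\bar i}\log\det g+\sum_{j,l}\frac{|\partial_lg_{i\bar j}|^2}{\mu_j\mu_l}.
\]
Hence $\Delta_v\log\det g_I\ge\sum_{i\in I}\mu_i^{-1}\partial_i\partial_{\bar i}\log\det g\ge-(C'+C)\tr_v\omega$. The constants $C$ come from the background metric and vanish when it is flat.
\end{proof}

\section{Reduction to a smooth problem on a compact manifold}\label{red}

We shall work with smooth functions $u,w,F$ on a compact K\"ahler manifold $(X,\omega)$ such that
\begin{gather}
\omega_u>0,\quad\omega_u^n=f\omega^n,\quad f\ge e^F,\quad\omega_w\ge\kappa\omega,\quad\rho:=u-w\ge0,\label{model}\\
|u(x)-u(y)|\le C_1d(x,y)^\alpha+\eta,\qquad f\le e^{F+\eps}\ \text{ on }D_2 .\label{model2}
\end{gather}
Here $\kappa,\alpha\in(0,1]$ and $\eta\in[0,1]$. There are two cases.
\begin{itemize}
\item In the \emph{global model}, $D_1=D_2=X$, $w=\min u$ and $\kappa=1$.
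\item In the \emph{local model}, $X$ is the flat torus $\mathbb C^n/8\mathbb Z^{2n}$, $D_1=B_1$, $D_2=B_2$, and $\rho\ge m>0$ outside $B_{1/2}$.
\end{itemize}
Unless stated otherwise, constants may depend on $(X,\omega),\eps,\kappa,\alpha,C_1,m$ and $\|F\|_{C^2}$. They do not depend on $\eta$ or on the derivatives of $u$ and $w$.

Consider first the solution in Theorem \ref{compact}. Approximate $fe^{-F}$ in $L^2$ by smooth functions with values in $[1,e^\eps]$, and add to $F$ constants tending to $0$ to restore the total mass. By Section 2, the solution is a uniform limit of global models with $\eta\to0$.

Next let $u\in PSH(B_4)\cap C(B_4)$ satisfy \eqref{dens}. After dividing $u$ by a large constant, we may assume $|u|\le\frac12$ and $e^{F+\eps}\le1$ on $\bar B_3$. Solving smooth Dirichlet problems in $B_3$, we find smooth solutions $u_i\to u$, uniformly on $\bar B_3$, whose densities satisfy \eqref{dens}.

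Let $\Phi=|z|^2-6$. Let $\widetilde{\max}\ge\max$ be a regularized maximum. It is smooth, convex and nondecreasing, it commutes with adding a constant to both arguments, and it equals $\max$ when the arguments differ by at least $1$. The function
\[
\tilde u_i=\widetilde{\max}(u_i,\Phi)-\Phi
\]
equals $u_i-\Phi$ on $B_2$ and vanishes near $\partial B_3$. We extend it by zero to the torus. In $B_3$, the form $\omega_{\tilde u_i}$ dominates a convex combination of $dd^cu_i$ and $\omega$, so its density is at least $e^F$. Outside $B_2$ we interpolate between $F$ and the constant $\min_{\bar B_3}F$. Then $\omega_{\tilde u_i}^n\ge e^F\omega^n$ on the whole torus.

Suppose in addition that $u\in C^\alpha(B_4)$ and that
\begin{equation}\label{support}
u-w\ge m|z|^2\ \text{ on }B_4\qquad\text{for some }w\in PSH(B_4)\cap C(B_4),\ m>0 .
\end{equation}
Mollify $w$, add $\frac m2|z|^2$, and subtract a small constant. This gives smooth functions $w_i$ on $\bar B_3$ with
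\[
dd^cw_i\ge\tfrac m2\omega,\qquad\tfrac m2|z|^2\le u_i-w_i\le u-w+o(1).
\]
Put $\tilde w_i=\widetilde{\max}(w_i,\Phi-\frac m8)-\Phi$, extended by $-\frac m8$. Then $(\tilde u_i,\tilde w_i)$ is a local model with $m/8$ in place of $m$, with $\kappa=\min(1,m/2)$, and with $\eta\to0$. Moreover $\rho\le u-w+o(1)$ on $B_2$.

\section{Construction of the regularizations}

\subsection{The obstacle problem}

\begin{prop}\label{obst}
Assume \eqref{model}, and let $1\le k\le n-1$. Let $A>0$ satisfy $A\kappa\ge2(C_X+\|dd^cF\|_{L^\infty})$, and let $t\ge t_*(n,\kappa,\max F)$. Then there is a function $v$ with bounded complex Hessian for which the following hold, with
\[
G=e^{t+A(v-w)},\qquad\phi=v-u,\qquad U=\{\phi>0\}.
\]
\begin{enumerate}
\item $u\le v\le\max u$, $\omega_v>0$ and $\omega_v^n\ge e^F\omega^n$.
\item $\sigma_k(\omega_v)\le G$ a.e., with equality a.e.\ on $U$.
\item Let $V$ be open and $\psi\in C^2(V)\cap C(\bar V)$. Suppose that $\psi\ge u$ and $(\tr\omega_\psi)_+^k<e^{t+A\rho-1}$ in $V$, and that $\psi\ge\max u$ on $\partial V$. Then $v\le\psi$ in $V$.
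\item For fixed $A$ and an increasing sequence of values of $t$, the functions $v$ can be chosen to form a nonincreasing sequence.
\end{enumerate}
\end{prop}

\begin{proof}
For $\beta\ge1$ and $s\in[0,1]$, consider the equation
\begin{equation}\label{pen}
\log\sigma_k(\omega_v)=t+A(v-sw)-e^{-\beta(v-su)},\qquad\omega_v>0 .
\end{equation}
Let $v$ be a smooth solution, and let $x$ be a minimum point of $\log(\omega_v^n/\omega^n)-F$. Apply $\Delta_v$ to \eqref{pen} at $x$. On the left we use Lemma \ref{AY}. On the right we use $\omega_{sw}\ge\kappa\omega$ and the concavity of $y\mapsto-e^{-\beta y}$. The result is
\begin{equation}\label{key}
\frac{A\kappa}2\tr_v\omega+\beta e^{-\beta(v-su)}\big(\tr_v\omega_{su}-n\big)\le An\qquad\text{at }x .
\end{equation}

\emph{Step 1: existence.} In this step constants may depend on $\beta,t,A,u,w$, but not on $s$. For $s=0$ there is a constant solution. The right hand side of \eqref{pen} is strictly increasing in $v$, so the linearized operator is invertible. Evaluating \eqref{pen} at the extrema of $v$ bounds $|v|$, and hence bounds $\sigma_k(\omega_v)$ from above.

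By \eqref{key}, at $x$ either $\tr_v\omega_{su}\le n$ or $\tr_v\omega\le2n/\kappa$. In both cases $\omega_v\ge c\omega$ at $x$. Therefore $\omega_v^n\ge c\omega^n$ on $X$.

Let $\mu_1\ge\dots\ge\mu_n$ be the eigenvalues of $\omega_v$. The bound $\mu_1\cdots\mu_k\le C$ gives $\mu_k\le C$, so $\mu_1\cdots\mu_{n-1}\le C$. Hence $\mu_n\ge c$, and then $\mu_1\le C$. Thus $v$ is bounded in $C^1$, and the Evans-Krylov and Schauder estimates apply. The continuity method gives a smooth solution $v_\beta$ for $s=1$.

\emph{Step 2: estimates independent of $\beta$.} Wherever $v_\beta>u$, equation \eqref{pen} gives
\begin{equation}\label{big}
\log\sigma_k(\omega_{v_\beta})\ge t+A\rho-1\ge t-1 .
\end{equation}
At a maximum of $v_\beta$ we have $\sigma_k\le\binom nk$, so $v_\beta\le\max u$ if $t_*$ is large. At a negative minimum of $v_\beta-u$ we have $\sigma_k(\omega_{v_\beta})\ge\sigma_k(\omega_u)$, so $e^{-\beta(v_\beta-u)}\le C$ there. Hence $v_\beta\ge u-C/\beta$, with $C$ independent of $\beta$.

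Let $\delta$ be the value of $\omega_{v_\beta}^n/(e^F\omega^n)$ at its minimum point $x$, and suppose $\delta<1$. The arithmetic-geometric mean inequality gives $\tr_{v_\beta}\omega_u\ge n\delta^{-1/n}>n$ at $x$. Then \eqref{key} gives $\omega_{v_\beta}\ge\frac\kappa{2n}\omega$ at $x$. Since also $\omega_{v_\beta}^n\le e^{F}\omega^n$ at $x$, the value of $\sigma_k$ there is bounded in terms of $n,\kappa$ and $\max F$. If $t_*$ is large, \eqref{big} forces $v_\beta(x)\le u(x)$. Now \eqref{key} gives $\beta(\delta^{-1/n}-1)\le A$. In every case,
\[
\omega_{v_\beta}^n\ge(1+A/\beta)^{-n}e^F\omega^n\qquad\text{on }X.
\]
As in Step 1, it follows that $c\omega\le\omega_{v_\beta}\le C\omega$ independently of $\beta$.

\emph{Step 3: the limit.} A subsequence of $v_\beta$ converges uniformly, as $\beta\to\infty$, to a function $v$ with bounded complex Hessian. The last term of \eqref{pen} is negative, and it tends to zero locally uniformly on $U$. This gives (1) and (2).

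In (3), a positive maximum of $v_\beta-\psi$ over $\bar V$ would be interior. There $v_\beta>u$ and $\sigma_k(\omega_{v_\beta})\le(\tr\omega_\psi)_+^k$, which contradicts \eqref{big}. Finally, $v_\beta$ is nonincreasing in $t$ by the maximum principle, and a diagonal subsequence gives (4).
\end{proof}

In the two models we choose the parameters as follows. Given $N\ge2$, put
\[
A=A_0+Kt,\qquad A_0=1+\frac2\kappa\big(C_X+\|dd^cF\|_{L^\infty}\big),
\]
where $K=0$ in the global model and $K=2nN/(\alpha m)$ in the local model. Then
\begin{equation}\label{logG}
\log G=t(1+K\rho)+A_0\rho+A\phi .
\end{equation}

\begin{cor}\label{small}
Given $\gamma>0$, there is $t_0$ such that for $t\ge t_0$ and $\eta\le e^{-Nt}$,
\[
A\phi\le\gamma\ \text{ on }X,\qquad\phi\le Ce^{-Nt}\ \text{ and }\ G\ge e^{Nt}\ \text{ on }X\setminus D_1 .
\]
The constants $t_0$ and $C$ may also depend on $N$ and $\gamma$.
\end{cor}

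\begin{proof}
For small $r$, apply Proposition \ref{obst}(3) on $B_r(x)$ to the function
\[
\psi=\max_{\bar B_r(x)}u+(\osc_X u)\,\frac{d(x,\cdot)^2}{r^2},
\]
which has $\tr\omega_\psi\le Cr^{-2}$. We get $\phi(x)\le C_1r^\alpha+\eta$, provided $Cr^{-2k}\le e^{t+A\rho}$ on $B_r(x)$. We can always take $r=Ce^{-t/2k}$, which proves the first bound. In the local model with $x\notin B_1$, we can take $r=Ce^{-(1+Km)t/2k}$, which proves the second. The third follows from \eqref{logG}.
\end{proof}

\subsection{Nondegeneracy of solutions}

The following notion replaces strict convexity.

\begin{defn}
A plurisubharmonic function $u$ is \emph{nondegenerate} on an open set $V\subset\mathbb C^n$ if, for every $\theta>0$, there are $s>0$ and $\psi\in C(V)$ with $dd^c\psi\ge s\omega$ and $|\psi-u|\le\theta s$.
\end{defn}

For continuous $u$, we can decrease $s$ at will by replacing $\psi$ with a convex combination of $\psi$ and $u$. For $x\in V$, the function $w=\psi-\theta s-s|z-x|^2$ is plurisubharmonic and satisfies
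\begin{equation}\label{touch}
s|z-x|^2\le u-w\le s|z-x|^2+2\theta s .
\end{equation}
So nondegeneracy provides the supporting functions required in \eqref{support}.

In this subsection we assume only $\lambda\le MA(u)\le\Lambda$. We take $F=\log\lambda$ and $k=n-1$, and we put
\[
L=2^{n+2}\Lambda/\lambda,\qquad t_j=t_0+j\log L .
\]
Let $u$ be one of the smooth approximations of Section \ref{red}, and let $v_j,G_j$ be given by Proposition \ref{obst} on the torus with $t=t_j$. On $B_2$ we add $\Phi$ back, so that $u$ and $v_j$ are plurisubharmonic there. Define
\[
\psi_0=v_0,\qquad\psi_{j+1}=u+\frac{(v_{j+1}-u)+(\psi_j-u)}{L+1}.
\]
We shall see that at each step the lower bound for $dd^c\psi_j$ drops by a factor $L$, while $\psi_j-u$ drops by the larger factor $L+1$.

\begin{lem}\label{step}
Suppose that $\Gamma_j\le G_j\le2\Gamma_j$ and $\Gamma_{j+1}\ge L\Gamma_j$ for some continuous functions $\Gamma_j$. Then $dd^cv_j$ and $dd^c\psi_j$ are both at least $\frac\lambda{2\Gamma_j}\omega$ on $B_2$. Moreover, let $V\Subset B_2$ be a ball, and let $q$ be smooth with $dd^cq\le\frac\lambda{4\Gamma_j}\omega$. Then the maximum over $\bar V$ of
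\[
\Xi=(v_{j+1}-u)+(\psi_j-u)-q
\]
is attained on $\partial V$ or at a point where $v_{j+1}=u$.
\end{lem}

\begin{proof}
The least eigenvalue of $dd^cv_j$ is at least $\sigma_n/\sigma_{n-1}\ge\lambda/(2\Gamma_j)$. The bound for $\psi_j$ follows by induction, since $\psi_{j+1}=\big((L-1)u+v_{j+1}+\psi_j\big)/(L+1)$.

The function $a=\frac12(v_{j+1}+\psi_j-q)$ is plurisubharmonic. On $V\cap\{v_{j+1}>u\}$ it satisfies
\[
MA(a)\ge2^{-n}\frac\lambda{4\Gamma_j}\,\sigma_{n-1}(dd^cv_{j+1})\ge2^{-n-2}L\lambda=\Lambda\ge MA(u).
\]
As $\Xi=2(a-u)$, the comparison principle finishes the proof.
\end{proof}

We first apply this in the setting of Theorem \ref{main}.

\begin{prop}\label{close}
Let $u\in PSH(B_4)\cap C(B_4)$ satisfy $\lambda\le MA(u)\le\Lambda$. Let $w_0\in C^2(B_4)$ satisfy $|w_0|\le C_0$ and $\Delta w_0\le C_0$. If $|u-w_0|\le\delta_0$, then $\|u\|_{C^{1/n}(B_{1/2})}\le C$, and for every $j$ there is $\psi\in C(B_{1/2})$ with
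\[
dd^c\psi\ge C^{-1}L^{-j}\omega,\qquad|\psi-u|\le C(L+1)^{-j}.
\]
Here $\delta_0>0$ and $C$ depend only on $n,C_0,\lambda,\Lambda$.
\end{prop}

\begin{proof}
It suffices to treat the normalized smooth approximations of Section \ref{red}, for which $|u-w_0|\le\delta:=2\delta_0$. On the torus take $w=\min\tilde u$ and $\kappa=1$. Since $\omega$ is flat and $F$ is constant, every $A>0$ is allowed. Fix $A$ with $A\osc\tilde u\le\log2$. Then Lemma \ref{step} applies with $\Gamma_j=e^{t_j}$. We choose the $v_j$ nonincreasing.

For $x\in\bar B_1$, apply Proposition \ref{obst}(3) on $B_1(x)$ to $w_0+\delta-\Phi+(\osc\tilde u)|z-x|^2$. If $t_0$ is large, depending only on the data, we get $v_0-u\le2\delta$ on $\bar B_1$. Put
\[
h_j=2\delta(L+1)^{-j},\qquad d_j^2=4(L+1)\Gamma_jh_j/\lambda,\qquad r_0=1,\qquad r_{j+1}=r_j-d_j .
\]
Since $d_j^2=C\delta\,(L/(L+1))^j$, all the $r_j$ exceed $\frac12$ when $\delta$ is small.

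We claim that $\psi_j-u\le h_j$ on $\bar B_{r_j}$. This holds for $j=0$. If it holds for $j$, then on $\bar B_{r_j}$
\begin{equation}\label{vj}
v_{j+1}-u\le v_j-u\le(L+1)(\psi_j-u)\le(L+1)h_j .
\end{equation}
For $x\in\bar B_{r_{j+1}}$, apply Lemma \ref{step} with $V=B_{d_j}(x)$ and $q=\lambda|z-x|^2/(4\Gamma_j)$. On $\partial V$ we have $q=(L+1)h_j$, so $\Xi\le h_j$ there by \eqref{vj}. The same bound holds where $v_{j+1}=u$. Hence $\Xi(x)\le h_j$, which says that $(\psi_{j+1}-u)(x)\le h_{j+1}$. The claim follows, and we may take $\psi=\psi_j$.

On the torus the eigenvalues of $\omega_{v_j}$ satisfy $\mu_1\le\sigma_{n-1}/\mu_n^{n-2}\le CL^{(n-1)j}$. So $v_j$ is Lipschitz with constant $CL^{(n-1)j}$. By \eqref{vj},
\[
|u(x)-u(y)|\le CL^{-j}+CL^{(n-1)j}|x-y|\qquad\text{on }B_{1/2}
\]
for every $j$. This gives the H\"older bound.
\end{proof}

For H\"older continuous solutions, a single supporting function is enough.

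\begin{prop}\label{prop}
Let $u\in PSH(B_4)\cap C^\alpha(B_4)$ satisfy $\lambda\le MA(u)\le\Lambda$ and \eqref{support}. Then $u$ is nondegenerate on $\{u-w<\theta m\}$, for some $\theta=\theta(n,\alpha,\Lambda/\lambda)\in(0,\frac14)$.
\end{prop}

\begin{proof}
Work in the local models of Section \ref{red}, with $N=2$ and $\gamma=\frac12$ in Corollary \ref{small}. Any given finite number of the steps below is valid once $\eta$ is small enough, and the constants do not depend on the number of steps.

By \eqref{logG}, Lemma \ref{step} applies with $\Gamma_j=e^{t_j(1+K\rho)+A_0\rho}$. Take $V=B_{3/2}$ and $q=0$, and put $h_j=\max_{\bar V}(\psi_j-u)$. Since $v_{j+1}-u\le CL^{-2j}$ on $\partial V$, we obtain
\[
h_{j+1}\le\frac{h_j+CL^{-2j}}{L+1}.
\]
As $L^2>L+1$, this gives $h_j\le C(L+1)^{-j}$.

Choose $\theta'>0$ with $L^{1+\theta'}<L+1$. On $V\cap\{K\rho<\theta'\}$ we have $dd^c\psi_j\ge cL^{-(1+\theta')j}\omega$, and $h_j=o(L^{-(1+\theta')j})$. For small $\eta$ this set contains $\{u-w<\theta m\}$, if $\theta$ is small in terms of $n,\alpha,\theta'$. For each $j$ it remains to use an approximation whose distance to the original solution is less than $(L+1)^{-j}$.
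\end{proof}

We deduce a complex counterpart of Caffarelli's strict convexity theorem.

\begin{prop}\label{strict}
Let $\Omega,u,w$ be as in Theorem \ref{domain}. Then $u$ is nondegenerate in a neighborhood of every point of $\{u<w\}$.
\end{prop}

\begin{proof}
Let $\Sigma$ be the relatively closed set of points of $\Omega$ that have no such neighborhood. Suppose that $\Sigma$ meets $\{u<w\}$. For small $m>0$, the function $u-w-m|z|^2$ attains its minimum over $\Sigma$ at some point. We translate, rescale, add an affine function to $w$, and rename $m$, so that
\[
0\in\Sigma,\qquad\bar B_4\subset\Omega,\qquad(u-w)(0)=0,\qquad u-w\ge m|z|^2\ \text{ on }\Sigma .
\]
Let $\theta$ be given by Proposition \ref{prop}. The compact subset of $\bar B_4$ on which $u-w\le m|z|^2-\theta m/4$ does not meet $\Sigma$. So there is a nonnegative $\xi\in C_c^\infty(\Omega\setminus\Sigma)$ with
\[
u-w+\xi\ge m|z|^2-\theta m/4\qquad\text{on }\bar B_4 .
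\]

Cover the support of $\xi$ by open sets $V_l'\Subset V_l\subset\Omega$, $1\le l\le J$, such that $u$ is nondegenerate on $V_l$. Take cutoff functions $\zeta_l\in C_c^\infty(V_l)$ with $0\le\zeta_l\le1$ and $\zeta_l=1$ on $V_l'$. Given a small $\theta'>0$, choose a common $s\in(0,1)$ and functions $\psi_l\in C(V_l)$ with $dd^c\psi_l\ge s\omega$ and $|\psi_l-u|\le\theta's$. Consider
\[
\max\{u,\ \psi_l+\theta's(4\zeta_l-2)\}.
\]
This function is plurisubharmonic if $\theta'$ is small. It equals $\psi_l+2\theta's$ on $V_l'$, and it equals $u$ where $\zeta_l<\frac14$, so we extend it by $u$ to $\Omega$. The average $\psi$ of these $J$ functions is plurisubharmonic on $\Omega$ and satisfies
\[
0\le\psi-u\le3\theta's,\qquad dd^c\psi\ge\frac sJ\,\omega\ \text{ on }\bigcup_lV_l' .
\]

Fix $c\in(0,\frac12)$ with $c\,dd^c\xi\le\omega/(2J)$, and take $\theta'\le c\theta m/12$. Put $s'=cs$. Then
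\[
w'=(1-s')\psi+s'(w-\xi)-s'\theta m/2
\]
is plurisubharmonic. It satisfies $u-w'\ge s'm|z|^2$ on $B_4$ and $(u-w')(0)\le\theta s'm/2$. Proposition \ref{prop} now shows that $0\notin\Sigma$, a contradiction.
\end{proof}

\section{Some measure theoretic lemmas}

We return to the two models and take $k=1$. Fix $N\ge2$, and use Corollary \ref{small} with $\gamma=\min(n\eps,\frac12)$. Throughout this section, $t\ge t_0$ with $t_0$ large, and $\eta\le e^{-Nt}$. Define
\[
\nu=\mathbf 1_{D_1}f\omega^n,\qquad H=\frac{\tr\omega_u}G .
\]
The second derivatives of $\phi$ vanish a.e.\ on $\{\phi=0\}$. Hence $H\le1$ a.e.\ outside $U$, while $H=\tr\omega_u/\tr\omega_v$ a.e.\ on $U$. Since $\int_X\tr\omega_v\,\omega^n=n\int_X\omega^n$, Corollary \ref{small} gives
\begin{equation}\label{layer}
\int_{U\setminus D_1}\omega^n\le Ce^{-Nt}.
\end{equation}

The first lemma bounds the average of $H$ on $U$.

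\begin{lem}\label{mean}
We have $\int_UH\,d\nu\le2e^\eps\nu(U)+Ce^{-Nt}$.
\end{lem}

\begin{proof}
Let $\Psi=\log G-F$. For large $t_0$,
\[
\Delta\Psi=A(\tr\omega_v-\tr\omega_w)-\Delta F\le2AG.
\]
Take $\zeta\in C_c^\infty(D_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $D_1$. In the expansion of $\Delta(\zeta^2e^{-\Psi})$, the term $\zeta^2e^{-\Psi}|\partial\Psi|^2$ absorbs the cross term, so
\[
\Delta(\zeta^2e^{-\Psi})\ge-e^{-\Psi}\big(2AG\zeta^2+C\mathbf 1_{D_2\setminus D_1}\big).
\]
We have $e^{-\Psi}=e^F/G$, and $-\Delta\phi=G(H-1)\mathbf 1_U$ a.e. Integration by parts gives
\[
\int_U\zeta^2(H-1)e^F\omega^n=-\int_X\phi\,\Delta(\zeta^2e^{-\Psi})\,\omega^n\le\int_U\zeta^2e^F\omega^n+Ce^{-Nt},
\]
where we used $2A\phi\le1$ and the bound for $\phi$ outside $D_1$. The lemma follows from \eqref{layer} and $e^F\le f\le e^{F+\eps}$.
\end{proof}

The second lemma is where the Monge-Amp\`ere equation enters.

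\begin{lem}\label{contact}
The set $E=U\cap\{|\log H|\le4n\eps\}$ satisfies $\nu(E)\ge\frac34\nu(U)-Ce^{-Nt}$.
\end{lem}

\begin{proof}
Let $s=4\eps$. We first construct an open set $D$ with $D_1\subset D\subset D_2$, a weight $0\le\zeta\le1$ equal to $1$ on $D_1$, and a bounded $s\omega$-plurisubharmonic function $\chi\le su-\phi$ on $D$. They will satisfy
\begin{equation}\label{mass}
\int_D\zeta\,(s\omega+dd^c\chi)^n\ge s^n\int_D\zeta f\omega^n-Ce^{-Nt},
\end{equation}
and the measure $(s\omega+dd^c\chi)^n$ on $D$ will be carried by $\mathcal C=\{\chi=su-\phi\}$.

In the global model take $D=X$ and $\zeta=1$, and let $\chi$ be the largest $s\omega$-plurisubharmonic function below $su-\phi$. Then \eqref{mass} follows from Stokes' theorem.

In the local model put $\tau=|z|^2-\frac94$, $D=B_{3/2}$ and $\zeta=\tau_+-\max(\tau,-1)$. Let $R=\osc_Xu$, so that $\phi\le R$, and let $\eta'=\sup_{B_2\setminus B_1}\phi\le Ce^{-Nt}$. Let $\chi$ be the largest $s\omega$-plurisubharmonic function on $B_2$ below $su-\phi+R\tau_+$. Then
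\[
su-\eta'+R\tau\le\chi\le su+R\tau_+\qquad\text{on }B_2 .
\]
With $\Theta=\sum_{j=0}^{n-1}(s\omega+dd^c\chi)^j\wedge(s\omega_u)^{n-1-j}$, integration by parts gives
\[
\int\zeta\big((s\omega+dd^c\chi)^n-(s\omega_u)^n\big)=\int_{\bar D}(\chi-su)\,dd^c\zeta\wedge\Theta\ge\int_{\bar D}(\chi-su)\,dd^c\tau_+\wedge\Theta ,
\]
because $\chi\le su$ on $\bar D$. On $\bar D$, the measure $dd^c\tau_+\wedge\Theta$ is carried by $\partial D$, where $\chi-su\ge-\eta'$. Its mass is bounded by the Chern-Levine-Nirenberg inequality. This proves \eqref{mass}. In both models the assertion about $\mathcal C$ is Lemma \ref{pp}(3).

On $D$ we have $\chi+v\le(1+s)u$, with equality on $\mathcal C$. By Lemma \ref{pp}(1),
\[
\mathbf 1_{\mathcal C}\big((1+s)\omega+dd^c(\chi+v)\big)^n\le(1+s)^nf\omega^n .
\]
In particular $(s\omega+dd^c\chi)^n=g\omega^n$ on $D$ for a bounded function $g$. Since $\omega_v^n\ge e^F\omega^n$, Lemma \ref{pp}(2) gives $g^{1/n}+e^{F/n}\le(1+s)f^{1/n}$ a.e.\ on $\mathcal C$. Therefore
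\[
g\le(s+\eps/n)^nf\qquad\text{a.e.\ on }\mathcal C.
\]
On $\mathcal C\setminus U$ we have $\chi=su$, while $\chi\le su$ throughout $D$. So Lemma \ref{pp}(1) gives $g\le s^nf$ a.e.\ outside $U$. Inserting these two bounds in \eqref{mass}, we find
\[
s^n\int_{U\cap D}\zeta f\omega^n\le(s+\eps/n)^n\int_{U\cap\mathcal C}\zeta f\omega^n+Ce^{-Nt}.
\]
As $(1+\frac1{4n})^{-n}\ge\frac34$, this and \eqref{layer} give $\nu(U\cap\mathcal C)\ge\frac34\nu(U)-Ce^{-Nt}$.

It remains to show that almost every point of $U\cap\mathcal C$ lies in $E$. At a point of $\mathcal C$, the function $(1+s)u-v$ touches $\chi$ from above. If $v$ has a second order expansion there, the sub-mean value inequality on complex lines gives $\omega_v\le(1+s)\omega_u$. So the eigenvalues of $\omega_v$ with respect to $\omega_u$ are at most $e^{4\eps}$. Their product is at least $e^{-\eps}$, so each is at least $e^{-4n\eps}$. Taking traces gives $|\log H|\le4n\eps$.
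\end{proof}

\section{The $W^{2,p}$ estimate}

\subsection{Power decay of the measure of the bad set}

Define
\[
b=5n\eps,\qquad C_2=3e^{(n+1)\eps},\qquad b'=b+\log(2C_2),\qquad\vartheta=\frac{2C_2e^b}{1+2C_2e^b},
\]
and
\begin{equation}\label{pn}
p_n(\eps)=\max\Big\{\frac{\log3}{2b},\ 1+\frac{\log(1/\vartheta)}{b+b'}\Big\}.
\end{equation}
From now on $N=p_n(\eps)+2$.

\begin{prop}\label{decay}
In either model, if $t\ge t_0$ and $\eta\le e^{-Nt}$, then
\[
\int_{\{H>1\}}H\,d\nu\le Ce^{-p_n(\eps)t}.
\]
\end{prop}

\begin{proof}
The function
\[
S=\frac{\log\tr\omega_u-A_0\rho}{1+K\rho}
\]
does not depend on $t$. By \eqref{logG}, $\log H=(1+K\rho)(S-t)-A\phi$, where $0\le A\phi\le n\eps$. Two consequences follow.
\begin{itemize}
\item On $E$ we have $S>t-b$.
\item Where $S>t+b$, we have $\log H\ge S-t-n\eps>4n\eps$. Almost every such point lies in $U\setminus E$.
\end{itemize}
Put $M(t)=\nu(\{S>t\})$ and $I(t)=\int_{\{S>t\}}e^S\,d\nu$. Where $S\ge0$ we have $e^S\le\tr\omega_u$. Hence $M$ and $I$ are bounded by a constant $C$ on $[0,\infty)$. We may assume $t_0\ge b$.

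Lemma \ref{contact} gives
\begin{equation}\label{UM}
\nu(U)\le\tfrac43M(t-b)+Ce^{-Nt}
\end{equation}
and
\begin{equation}\label{it1}
M(t+b)\le\nu(U\setminus E)\le\tfrac14\nu(U)+Ce^{-Nt}\le\tfrac13M(t-b)+Ce^{-Nt}.
\end{equation}

Next, Lemma \ref{mean} and \eqref{UM} give
\[
I(t+b')\le I(t+b)\le e^{t+n\eps}\int_UH\,d\nu\le C_2e^tM(t-b)+Ce^{(1-N)t}.
\]
Splitting $\{S>t-b\}$ at the level $t+b'$, we have
\[
e^tM(t-b)\le e^{-b'}I(t+b')+e^b\big(I(t-b)-I(t+b')\big).
\]
Since $C_2e^{-b'}\le\frac12$, the last two inequalities combine to give
\begin{equation}\label{it2}
I(t+b')\le\vartheta I(t-b)+Ce^{(1-N)t}.
\end{equation}

Inequalities \eqref{it1} and \eqref{it2} also hold with $t$ replaced by any smaller value that is at least $t_0$. We iterate them and use $M(t)\le e^{-t}I(t)$. As $N>p_n(\eps)$, we obtain $M(t-b)\le Ce^{-p_n(\eps)t}$. Since $\{H>1\}\subset U$ up to a null set, the proposition follows from Lemma \ref{mean} and \eqref{UM}.
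\end{proof}

\subsection{Control of the second derivatives and completion of the proofs}

\begin{prop}\label{Lp}
Let $1<p<p_n(\eps)$.
\begin{enumerate}
\item The solution in Theorem \ref{compact} satisfies $\|\tr\omega_u\|_{L^p(X)}\le C$.
\item There is $\theta=\theta(n,\alpha,\eps,p)\in(0,\frac14)$ with the following property. If $u\in PSH(B_4)\cap C^\alpha(B_4)$ satisfies \eqref{dens} and \eqref{support}, then
\[
\|\Delta u\|_{L^p(\{u-w<\theta m\})}\le C,
\]
where $C$ depends only on $n,p,\eps,\alpha,m$, $\|u\|_{C^\alpha}$ and $\|F\|_{C^2}$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\theta'>0$ with $q:=p_n(\eps)/(1+\theta')>p$. In (1) let $V=X$. In (2) let $V=\{u-w<\theta m\}\subset B_{1/2}$, where $\theta$ is so small that $K\rho<\theta'$ on $V$ in the approximating models with $\eta$ small.

In both cases \eqref{logG} gives $G\le T:=C_3e^{(1+\theta')t}$ on $V$, for a constant $C_3$. By Proposition \ref{decay}, the approximations satisfy
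\[
\int_V(\tr\omega_u-T)_+\,\omega^n\le CT\int_{\{H>1\}}H\,d\nu\le CT^{1-q}.
\]
Fix $T$ and let $\eta\to0$. For every large $T$, the Laplacian of a local potential of the limit is then, on $V$, the sum of a function bounded by $T$ and a measure of mass at most $CT^{1-q}$. Since $q>1$, this Laplacian is absolutely continuous. The set where its density exceeds $2T$ has measure at most $CT^{-q}$. This gives the $L^p$ bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
Combine Proposition \ref{Lp}(1) with the Calder\'on-Zygmund estimate for $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $x\in\bar B_{1/2}$. Rescale $B_{1/3}(x)$ to $B_4$ and apply Proposition \ref{close}. This determines $\delta_0$. It shows that $u$ is H\"older continuous and nondegenerate on $B_{1/24}(x)$, with uniform constants.

Now rescale $B_{1/24}(x)$ to $B_4$, and let $\theta$ be given by Proposition \ref{Lp}(2). By \eqref{touch}, there are a plurisubharmonic function $w$ and a number $m>0$, depending only on the data, such that
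\[
m|z|^2\le u-w\le m|z|^2+\theta m/2 .
\]
Proposition \ref{Lp}(2) bounds $\Delta u$ in $L^p$ on a ball of controlled radius about $x$. A covering of $\bar B_{1/2}$ and the interior Calder\'on-Zygmund estimate complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{domain}]
By Proposition \ref{strict}, $u$ is nondegenerate near each point of $\{u<w\}$. As in the previous proof, \eqref{touch} and Proposition \ref{Lp}(2) show that $u\in W^{2,p}$ near that point. If $u=0$ on $\partial\Omega$, then $u<0$ in $\Omega$ by the maximum principle, and we take $w=0$.

Suppose the uniform bound fails along a sequence $u_i$ with common bounds on the data. A subsequence converges uniformly to some $u\in C^\alpha(\bar\Omega)$. This limit vanishes on $\partial\Omega$, and $MA(u)$ lies between two positive constants. By Proposition \ref{strict}, $u$ is nondegenerate near every $x\in\overline{\Omega'}$. A supporting function for $u$ at $x$, lowered by $\|u_i-u\|_{L^\infty}$, is a supporting function for $u_i$. So Proposition \ref{Lp}(2) bounds $u_i$ in $W^{2,p}$ on a fixed neighborhood of $x$, for all large $i$. Covering $\overline{\Omega'}$ by finitely many such neighborhoods gives a contradiction.
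\end{proof}

\section{Some corollaries and an example}

\begin{proof}[Proof of Corollary \ref{cont}]
A continuous positive $f$ satisfies \eqref{dens} for every $\eps>0$, and $p_n(\eps)\to\infty$ as $\eps\to0$. Note that $\delta_0$ in Theorem \ref{main} does not depend on $\eps$ or $F$. This gives $W^{2,p}_{loc}$ for all $p$, and the Sobolev embedding gives $C^{1,\gamma}_{loc}$ for all $\gamma<1$.

By Li-Li-Zhang \cite{LLZ}, a $C^{1,\gamma}$ solution with $0<f\in C^\beta$ is of class $C^{2,\beta}$ provided $\gamma>1-\beta/(n(2+\beta)-1)$. The last assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spc}]
By Guedj-Ko\l odziej-Zeriahi \cite{GKZ}, a solution with bounded density and zero boundary values on such a domain is H\"older continuous. So Theorem \ref{domain} applies.
\end{proof}

Finally we show that the order $1/\eps$ is optimal. The example is weighted homogeneous, like the real examples of X.-J. Wang \cite{W}.

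\begin{prop}\label{example}
For $0<s<1$ let $(a_1,\dots,a_n)=(1+s,1-s,1,\dots,1)$. Define $u$ by $u(0)=0$ and, for $z\ne0$, by
\[
\sum_j|z_j|^2u^{-a_j}=1 .
\]
Then $u$ is plurisubharmonic and locally H\"older continuous, $u=1$ on $\partial B_1$, and $u\to|z|^2$ uniformly on $B_1$ as $s\to0$. Its density satisfies \eqref{dens} with $F$ constant and $\eps=(n+1)\log\frac{1+s}{1-s}$. However, $u\notin W^{2,p}(B_{1/2})$ for
\[
p>\frac{n(1+s)}s=\frac{2n(n+1)+o(1)}\eps\qquad(s\to0).
\]
\end{prop}

\begin{proof}
The function $u$ is smooth away from $0$, and $u(r^{a_1}z_1,\dots,r^{a_n}z_n)=r^2u(z)$ for $r>0$. In particular it is locally H\"older continuous. The boundary values and the convergence are clear from the definition.

Off the coordinate hyperplanes put
\[
x_j=\log|z_j|^2,\qquad m_j=|z_j|^2u^{-a_j},\qquad Q=\sum_ja_jm_j\in[1-s,1+s].
\]
Differentiating $\sum m_j=1$ once gives $\ell:=d\log u=Q^{-1}\sum_jm_j\,dx_j$. Differentiating again gives
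\[
D_x^2u=\frac uQ\sum_jm_j\big(dx_j-(a_j-\sqrt Q)\,\ell\big)^2 .
\]
The $n$ linear forms in parentheses have determinant $Q^{-1/2}$. Hence $u$ is plurisubharmonic. Since $\sum a_j=n$,
\[
\det u_{i\bar j}=\frac{u^nQ^{-n-1}\prod_jm_j}{\prod_j|z_j|^2}=Q^{-n-1}.
\]
A bounded plurisubharmonic function puts no Monge-Amp\`ere mass on the coordinate hyperplanes, so this proves the claim about the density.

If $u\in W^{2,p}(B_{1/2})$ with $p>2n$, then $u\in C^{1,1-2n/p}$. As $0$ is a minimum point, $u=O(|z|^{2-2n/p})$. But $u(z_1,0,\dots,0)=|z_1|^{2/(1+s)}$, so $p\le n(1+s)/s$.
\end{proof}

\end{document}
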